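\documentclass[11pt,a4paper]{amsart}
\usepackage[left=20mm,right=20mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\title{A linear bound on the height of simplification paths for the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\maketitle

\begin{center}
\begin{minipage}{0.8\textwidth}
\begin{small}
\textbf{Abstract.} We ask how large a triangulation of the 3-sphere has to become while it is being simplified by Pachner moves. We prove that a triangulation with $n$ tetrahedra can be brought to the boundary of the 4-simplex without ever exceeding $O(n)$ tetrahedra. This order is optimal. The previous bound, which follows from work of Mijatovi\'c in 2003, was $2^{O(n^2)}$, because it subdivides the triangulation along very large normal spheres. We cut along such a sphere without writing it out, using a geometric form of Je\.z's recompression and a fixed point lemma of Franks.

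\medskip

\textbf{2020 Mathematics subject classification}: Primary 57Q15, Secondary 57K30, 37E30.

\textbf{Key words.} Pachner moves, excess height, normal surfaces, recompression.
\end{small}
\end{minipage}
\end{center}

\section{Introduction}

This article is about the amount of room needed to simplify a triangulation of the 3-sphere. Take $n$ tetrahedra and glue their faces in pairs so as to obtain $S^3$. The gluing may be modified by four local operations, the \emph{Pachner moves}: one tetrahedron is replaced with four tetrahedra around a new vertex, two tetrahedra sharing a face are replaced with three tetrahedra around a new edge, or one of these operations is undone. By Pachner's theorem \cite{Pachner}, such moves lead from our triangulation to the boundary $\partial\Delta^4$ of the 4-simplex. However, the number of tetrahedra may have to go up before it can go down. How far up?

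This question matters in computational topology, where a triangulation is often simplified by exploring those that can be reached from it under a size limit. In high dimension it has no reasonable answer. For $S^d$ with $d\geq 5$, a computable limit would yield a recognition algorithm, which Novikov showed does not exist, and there is a similar obstruction for some 4-manifolds \cite{NB}. For the analogous question about diagrams of the unknot, Dynnikov \cite{Dynnikov} obtained a quadratic bound on the number of crossings.

For $S^3$, Mijatovi\'c \cite{Mijatovic} proved that $2^{O(n^2)}$ moves are enough, and King \cite{King} proved a similar bound for edge contractions and expansions. Burton \cite{Burton} called the number of additional tetrahedra used by a sequence of moves its \emph{excess height}. He pointed out that the only known bound on it is the one implied by \cite{Mijatovic}, whereas in his census of one-vertex triangulations with at most nine tetrahedra, two additional tetrahedra always suffice. To our knowledge the order of the upper bound has not been improved since, and Mijatovi\'c's estimate is still the one used in \cite{LackenbyAC}. Other recent work concerns the complexity of finding short sequences of moves \cite{TT} and triangulations that are hard to simplify \cite{Hard}.

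Our result (theorem \ref{main}) is that $O(n)$ tetrahedra are always enough. Since the first triangulation of the sequence already has $n$ tetrahedra, this determines the order of the size limit. The result holds both for arbitrary gluings and within the class of simplicial complexes.

Like \cite{King,Mijatovic}, we use the normal and almost normal spheres of Rubinstein and Thompson \cite{Rubinstein,Thompson}. Cutting along such a sphere $\Sigma$ simplifies the triangulation, because the regions between parallel sheets of $\Sigma$ can be flattened \cite{JR,Matveev}. The difficulty is to perform the cut by small steps, since $\Sigma$ may have exponentially many sheets. As the moves are reversible, we start from the flattened structure and erase $\Sigma$ from it in rounds. The sheets crossed by a transversal can be read as a word, as is done for curves in \cite{SSS}, and our rounds are modelled on the pair compression and block compression of Je\.z \cite{Jez}, from whom we also take the recurrence that keeps the size linear. Block compression is a single operation on words, but here it means unwinding a long spiral. We do this with a lemma of Franks \cite{Franks}, used as in the brick decompositions of Le Calvez and Sauzet \cite{LCS}.

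Section \ref{sec_not} contains the statement and the tools. In section \ref{sec_ind} we prove the theorem from a key lemma, whose proof occupies section \ref{sec_erase} and, for the spirals, section \ref{sec_spiral}. The translation of operations on cells into Pachner moves is done in the appendix.

\section{Notations and result}\label{sec_not}

We work in the piecewise linear category, and the constants in $O(\cdot)$ are universal. A \emph{triangulation} $T$ is a finite set of tetrahedra whose faces are glued affinely in pairs so as to give $S^3$. We write $|T|$ for the number of tetrahedra.

\begin{definition}
A \emph{path} is a finite sequence of triangulations, each obtained from the previous one by a Pachner move. Its \emph{height} is the largest number of tetrahedra in one of its terms. It is \emph{simplicial} if all its terms are simplicial complexes.
\end{definition}

\begin{theorem}\label{main}
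There is a constant $\kappa$ such that every triangulation $T$ of $S^3$ is joined to $\partial\Delta^4$ by a path of height at most $\kappa|T|$. If $T$ is a simplicial complex, the path can be chosen simplicial.
\end{theorem}

\begin{remark}
Thus any two triangulations of $S^3$ with at most $n$ tetrahedra are joined by a path of height at most $\kappa n$. Our paths use all four moves and change the number of vertices. We do not decide whether the excess height is $o(n)$.
\end{remark}

It will be easier to handle general cells than tetrahedra. A \emph{cellulation} is a finite CW decomposition in which each attaching map sends the open cells of some cellulation of the boundary sphere homeomorphically onto open cells. It is \emph{regular} if the closed cells are embedded. Unless stated otherwise, cellulations are cellulations of $S^3$. The second barycentric subdivision $\tau(X)$ of a cellulation $X$ is a simplicial complex. We set $\|X\|=|\tau(X)|$, and we write $X\sim_m Y$ if $\tau(X)$ and $\tau(Y)$ are joined by a simplicial path of height at most $m$.

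To a cell of $X$ of dimension $3-i$ we associate an $i$-handle, the star of its centre in $\tau(X)$. These handles and the components of their intersections form a regular cellulation $H(X)$, whose barycentric subdivision is $\tau(X)$.

A union of closed 3-cells of a regular cellulation is \emph{simple} if it is a single cell, or the union of two simple unions that meet in a disc. For instance, a union of handles is simple if it can be reduced to one handle by removing cancelling pairs one after another, without sliding. Indeed, the two handles of a pair meet in a disc, and their union meets the remaining handles in a disc.

If $A_1,A_2$ are simplicial triangulations, $A_1\# A_2$ denotes any triangulation obtained by removing a tetrahedron from each and joining the two boundaries by a \emph{neck} $\partial\Delta^3\times I$. The neck is triangulated by coning its squares and then its four prisms.

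\begin{lemma}\label{tools}
Let $X$ be a cellulation.
\begin{itemize}
\item[(i)] A triangulation $T$ is joined to $\tau(T)$ by a path of height $O(|T|)$, which is simplicial if $T$ is. Moreover, $X\sim_{O(\|X\|)}H(X)$.
\item[(ii)] Suppose that $Y$ subdivides $X$, and that for each 3-cell of $X$, the handles of the cells of $Y$ in its interior form a simple union. Then $X\sim_{O(\|Y\|)}Y$.
\item[(iii)] If $X$ is regular and the union of all its 3-cells but one is simple, then $\tau(X)$ is joined to $\partial\Delta^4$ by a simplicial path of height $O(\|X\|)$.
\item[(iv)] Suppose that a 2-sphere is a subcomplex of $X$, and let $X_1,X_2$ be obtained by keeping one side and replacing the other with a single 3-cell. Then $\tau(X)$ is joined to some $\tau(X_1)\#\tau(X_2)$ by a simplicial path of height $O(\|X\|)$.
\item[(v)] If $A_1$ is joined to $A_1'$ by a simplicial path of height $m$, then any $A_1\#A_2$ is joined to some $A_1'\#A_2$ by a simplicial path of height at most $m+|A_2|+O(1)$. Any $\partial\Delta^4\#A_2$ is joined to $A_2$ by a simplicial path of height $|A_2|+O(1)$.
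\end{itemize}
\end{lemma}

The proof is in the appendix. We will apply (ii) when each 3-cell is either cut along disjoint discs, or is a product $D\times I$ cut along $G\times I$, where the graph $G$ cuts the disc $D$ into discs. The complex dual to the interior cells is then a tree or a contractible planar complex. It is therefore collapsible, and the hypothesis of (ii) holds.

Besides Pachner's theorem and the basics of normal surfaces, we use three results. An \emph{octagonal sphere} is an embedded sphere made of normal triangles, normal quadrilaterals and exactly one octagon.
\begin{itemize}
\item[(RT)] If a triangulation of $S^3$ has one vertex and all its normal spheres are vertex links, then it contains an octagonal sphere (\cite{Rubinstein,Thompson}, see proposition 5.12 of \cite{JR}).
\item[(F)] Let $\varphi$ be an orientation-preserving homeomorphism of the plane. Suppose there are pairwise disjoint open discs $O_i$ and integers $j_i\geq1$, for $i\in\mathbb Z/k\mathbb Z$ with $k\geq1$, such that $\varphi(O_i)\cap O_i=\emptyset$ and $\varphi^{j_i}(O_i)\cap O_{i+1}\neq\emptyset$. Then $\varphi$ has a fixed point (proposition 1.3 of \cite{Franks}).
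\item[(C)] Two simplicial triangulations of a compact 3-manifold that agree on the boundary are related by Pachner moves leaving the boundary unchanged \cite{Casali}.
\end{itemize}
We will also often use the following consequence of the Jordan curve theorem.
\begin{itemize}
\item[$(*)$] If two open discs lie in a common open disc, every component of their intersection is an open disc.
\end{itemize}

\section{The induction on the number of tetrahedra}\label{sec_ind}

Let $T$ be a triangulation with $n$ tetrahedra. The boundary of the 3-handles of $H(T)$ is the union $L$ of the vertex links. We put normal and octagonal surfaces in standard position with respect to $H(T)$, away from the 3-handles.

A \emph{candidate} is an octagonal sphere, or a normal sphere that is not a vertex link. Its \emph{coordinates} are the numbers of its discs of each type, listed with the octagons first, then the quadrilaterals, then the triangles. When there are candidates, we let $\Sigma$ be the one whose coordinates are lexicographically least.

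The discs in which $\Sigma\cup L$ meets the handles of index at most 2 are the \emph{tiles}. They cellulate $\Sigma\cup L$, with three tiles at each vertex. Cutting these handles along $\Sigma$ gives \emph{pieces}. A piece is a \emph{slab} if it lies between two parallel tiles, and a \emph{core piece} otherwise. A slab is the product of a tile with an interval, whose direction we call \emph{vertical}.

The 2-handles contain no core piece, and each 1-handle contains one, which meets the 2-handles in three strips. A core piece of a 0-handle carries a trivalent graph on its boundary: the vertices are where it meets core pieces of 1-handles, and the edges are where it meets slabs along their vertical sides. A tetrahedron containing only triangles gives one core piece, with graph $K_4$. A tetrahedron containing quadrilaterals gives two, each with a theta graph. A tetrahedron containing the octagon gives two, each with two loops joined by a bar.

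Gluing the slabs along their common vertical sides gives $I$-bundles over compact connected surfaces, which we call \emph{gaps}. They are the components of the parallelity bundle \cite{LackenbyComp}. Our choice of $\Sigma$ ensures the following.

\begin{lemma}\label{gaps}
Every gap is the product of a disc with an interval.
\end{lemma}

The main step of the proof is the next lemma.

\begin{lemma}\label{key}
There is a cellulation $X_0$ whose 3-cells are the 3-handles, the core pieces and the gaps, such that $X_0\sim_{O(n)}H(T)$.
\end{lemma}

This lemma says that we can make $\Sigma$ a subcomplex with linear height, however many tiles it has. We now deduce the theorem from these two lemmas, and prove them afterwards.

\begin{proof}[Proof of theorem \ref{main}]
By lemma \ref{tools}(i), it is enough to join $\tau(T)$ to $\partial\Delta^4$ by a simplicial path of height at most $\kappa_0n$, where $\kappa_0$ is a large constant. We argue by induction on $n$.

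When $\Sigma$ exists, each of its sides $B_i$, $i=1,2$, determines a handle decomposition $\mathcal H_i$ of $S^3$. The 0-handles and 1-handles are the core pieces in $B_i$, the 2-handles are the gaps in $B_i$, and the 3-handles are those of $H(T)$ in $B_i$ together with a \emph{cap} replacing the other side. We view $\mathcal H_i$ as a regular cellulation. Capping the corresponding side of $X_0$ gives a subdivision of $\mathcal H_i$ with the same 3-cells. Hence, by lemmas \ref{key} and \ref{tools}, $\tau(T)$ is joined to some $\tau(\mathcal H_1)\#\tau(\mathcal H_2)$ with height $O(n)$.

\emph{Case where $\Sigma$ is normal.} Let $n_i$ be the number of 0-handles of $\mathcal H_i$ with graph $K_4$. Since $\Sigma$ has a quadrilateral, $n_1+n_2\leq n-1$. The 1-handles and the 0-handles with a theta graph form chains. If $n_i\geq1$, merging each chain into one 1-handle gives $H(T_i)$, where $T_i$ is a triangulation of $S^3$ with $n_i$ tetrahedra. We then set $A_i=\tau(T_i)$. If $n_i=0$, there is a single closed chain, which we merge into one 0-handle and one 1-handle. There are finitely many possible results, so by Pachner's theorem they are joined to $A_i=\partial\Delta^4$ with bounded height.

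By lemma \ref{tools}, $\tau(T)$ is thus joined to some $A_1\#A_2$ with height $O(n)$. We now use the induction hypothesis and lemma \ref{tools}(v) to remove $A_1$, and then simplify $A_2$. As $|A_2|\leq576n_2+5$, this has height at most $\kappa_0(n_1+n_2)+O(1)$ if $\kappa_0\geq576$. The whole path has height at most $\kappa_0n$ if $\kappa_0$ is large enough.

\emph{Case where $\Sigma$ is octagonal.} By the choice of $\Sigma$, all normal spheres are vertex links. In $\mathcal H_i$, we cut the 0-handle whose graph has a bar along two parallel discs crossing the bar once. This gives two 0-handles and a 1-handle, and the 2-handles run over this 1-handle once. By lemma \ref{tools}, it is enough to show that the handles other than the cap now form a simple union.

The union of the 2-handles and 3-handles is connected. So, working outwards from the cap, we can remove every other 3-handle together with a cancelling 2-handle. Next, as long as the remaining 2-handles run exactly once over some 1-handle, we remove the corresponding pair. What remains is a ball. If it has no 2-handle, it is a thickened tree and we are done.

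Otherwise, let $N$ be a component of the union of the remaining 2-handles and the 0-handles and 1-handles they meet. It is obtained by cutting a ball along discs, hence is a ball. The 2-handles run two or three times over each 1-handle of $N$, so the new 1-handle is not in $N$. On each 0-handle of $N$ they draw a subgraph without vertices of degree one. By inspection of the three graphs, this subgraph is connected, and each of its complementary discs is bounded by a cycle passing through three or four slabs of 2-handles of $H(T)$. Therefore $\partial N$, pushed slightly into $N$, is a normal sphere, hence a vertex link. As $N$ contains no vertex of $T$, the outside of this sphere is the neighbourhood of a single vertex, which meets the tetrahedra only in corners. But it contains the octagon, a contradiction.

\emph{Case where there is no candidate.} All normal spheres are vertex links, and $T$ has at least two vertices by (RT). We apply the argument of the previous case to $H(T)$ itself, with any 3-handle as the cap. The ball $N$ cannot exist, since its outside would contain only one vertex. Lemma \ref{tools}(i) and (iii) then give a path of height $O(n)$.
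\end{proof}

\begin{proof}[Proof of lemma \ref{gaps}]
We use an exchange argument in the manner of Jaco and Tollefson \cite{JT}. A twisted gap would contain a vertical M\"obius band, which together with a disc of $\Sigma\cup L$ would form a projective plane in $S^3$. So each gap is a product $F\times I$ with $F$ planar. If both its ends are in $L$, it is a 2-handle missing $\Sigma$. We may thus assume $F\times\{0\}\subset\Sigma$. The surface $F$ is not closed, as $\Sigma$ is not a vertex link.

Suppose that a simple closed curve $c$ in the interior of $F$ bounds no disc in $F$. Let $\Sigma_1$ be the component of $\Sigma\cup L$ containing $c\times\{1\}$. The annulus $c\times I$ separates the component of $S^3\setminus(\Sigma\cup L)$ in which it lies. We choose discs $D_0\subset\Sigma$ and $D_1\subset\Sigma_1$ bounded by its two boundary curves and lying on the same side of it. If $\Sigma_1=\Sigma$ these are the two disjoint discs, and otherwise there are two choices. Together with the annulus they bound a region $G$ whose interior misses $\Sigma\cup\Sigma_1$.

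Let $\Sigma'$ be obtained from $\Sigma_1$ by replacing $D_1$ with the annulus and a copy of $D_0$ pushed into $G$. Let $\Sigma''$ be obtained in the same way from $\Sigma$, replacing $D_0$ with a copy of $D_1$. Once the annulus is tilted, these are embedded spheres made of triangles, quadrilaterals and octagons, and their coordinates add up to those of $\Sigma$ and $\Sigma_1$. Note that every disc bounded by $c\times\{0\}$ in $\Sigma$, or by $c\times\{1\}$ in $\Sigma_1$, contains a boundary circle of $F$, hence meets a tile of a 0-handle.

We claim that $\Sigma'$ can be assumed to have the same coordinates as $\Sigma_1$.
\begin{itemize}
\item If $\Sigma_1=\Sigma$, each of $\Sigma',\Sigma''$ has two parallel discs in some 0-handle, so neither is a vertex link. If their coordinates were not those of $\Sigma$, one of them would be lexicographically smaller. It would have at most one octagon, hence be a candidate, which is impossible.
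\item If $\Sigma_1\subset L$, then $\Sigma'$ and $\Sigma''$ cannot both have a quadrilateral or an octagon, as they would be smaller candidates. So one of them is a vertex link. The other choice of discs exchanges them, so we may assume it is $\Sigma'$. It shares a triangle type with $\Sigma_1$, so it is the link of the same vertex.
\end{itemize}
We push $\Sigma'$ off $\Sigma_1$, towards $G$. Disjoint surfaces with the same coordinates are parallel tile by tile, and apart from a collar of $D_0$, the region $G$ lies between them. Hence $G$ is filled by vertical segments from $D_0$ to $D_1$. It is then part of the gap, so $c$ bounds a disc in $F$, a contradiction.
\end{proof}

\section{Proof of lemma \ref{key}}\label{sec_erase}

We will go from $X_0$ to $H(T)$ by erasing parts of $\Sigma$ and restoring parts of the boundaries of the handles. We first describe the intermediate cellulations.

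A \emph{panel} is a disc in which two pieces of different handles meet. From now on, \emph{edge} means edge of a tile. Each edge of $\Sigma$ lies on two tiles and on two panels, one on each side of $\Sigma$. A tile or a panel is \emph{inner} if it lies between two slabs. An inner panel is a vertical rectangle joining two edges. The tiles and panels that are not inner lie on $L$ or on core pieces, so they have $O(n)$ edges in total.

\begin{definition}
A \emph{state} is a pair $X=(S,W)$, where $S$ is a set of tiles, called \emph{floors}, and $W$ is a set of panels, called \emph{walls}. They must contain all the tiles and panels that are not inner, and satisfy:
\begin{itemize}
\item[$(S_1)$] If exactly one of the tiles at an edge of $\Sigma$ is a floor, both panels at this edge are walls.
\item[$(S_2)$] If exactly one of the panels at an edge of $\Sigma$ is a wall, both tiles at this edge are floors.
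\item[$(S_3)$] The walls cut the interior of each gap into products of an open disc with an interval.
\end{itemize}
An edge as in $(S_2)$ is a \emph{wall end}. The \emph{perimeter} $p(X)$ is the number of pairs $(x,e)$, where $x$ is a floor and $e$ is an edge of $x$ lying on a wall. The perimeter of a set of floors is defined in the same way.
\end{definition}

We call the products in $(S_3)$ \emph{layers}. If an end of a layer contains a tile that is not a floor, then it contains no floor by $(S_1)$, and by $(S_2)$ it is also an end of the layer on its other side. Hence the floors and walls cut the interior of the union of the slabs into stacks of layers, which we call \emph{prisms}. A prism is the product of an open disc, its \emph{base}, with an interval.

A \emph{face} is a component of the union of the floors minus the walls. Let us check that the faces are open discs. A face in $L$ is an end of a layer, and a tile of $\Sigma$ that is not inner is a face by itself. The other faces consist of inner tiles and are called \emph{inner}. Such a face is a component of $U\cap V$, where $U,V$ are the ends of the layers on its two sides, so by $(*)$ we only need $U\cup V\neq\Sigma$. An octagon lies in neither $U$ nor $V$, so we may assume that $\Sigma$ is normal. A gap with an end in $L$ meets no quadrilateral. A gap with both ends in $\Sigma$ has disjoint ends, as $\Sigma$ separates, so each end has at most half of the quadrilaterals and at most half of the tiles. If $U\cup V=\Sigma$, both gaps must be of the second kind. Then $U$ and $V$ share no tile, so they are disjoint open sets, contradicting the connectedness of $\Sigma$.

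A state therefore defines a cellulation, which we also denote by $X$. Its 3-cells are the 3-handles, the core pieces and the prisms. Its horizontal 1-cells are the edges lying on both a floor and a wall, and its 0-cells are their endpoints. The other 1-cells are the vertical sides of the walls, merged between consecutive 0-cells. The 2-cells are the faces and the walls, the latter being merged across the edges that lie on no floor. There are $O(p(X))$ 1-cells, each of valence at most four, so $\|X\|=O(p(X))$.

We let $X_0$ be the state in which all tiles are floors and no inner panel is a wall. It satisfies $(S_3)$ by lemma \ref{gaps}. It has perimeter $O(n)$, and its number $N_0$ of wall ends is $O(n)$.

\begin{lemma}\label{step}
Let $X=(S,W)$ and $X'=(S',W')$ be states with $S'\subset S$ and $W\subset W'$. If every vertical segment missing $S'$ meets $S$ at most twice, then $X\sim_{O(p(X'))}X'$.
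\end{lemma}

\begin{proof}
The pair $Y=(S,W')$ inherits $(S_1)$ from $X$, and $(S_2)$ and $(S_3)$ from $X'$, so it is a state. It subdivides $X$ by cutting the prisms vertically, and it subdivides $X'$ by cutting each prism along at most two cross-sections. The bases of the prisms of $X'$ have at most $p(X')$ sides in total, so $p(Y)\leq3p(X')$. We conclude by applying lemma \ref{tools}(ii) twice.
\end{proof}

We now define the erasing operation. Let $\mathcal F$ be a set of inner faces of $X=(S,W)$, possibly empty, and let $S'$ be $S$ minus their tiles. From each wall end we move vertically, away from its wall, until we first arrive at an edge lying on $W$ or on $S'$. We add the panels travelled to $W$, call the result $W'$, and set $X\setminus\mathcal F=(S',W')$. In particular, all the panels at an edge lying on $W$ are in $W'$.

\begin{lemma}\label{erase}
Suppose that $X$ has at most $N_0$ wall ends. Then $X\setminus\mathcal F$ is a state with at most $N_0$ wall ends, each end of each of its prisms lies in a single face of $X$, and
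\[
p(X\setminus\mathcal F)\leq p(X)-p(\mathcal F)+2N_0 .
\]
\end{lemma}

\begin{proof}
At an edge that is not on $W$, the two tiles are either both outside $S$ or in the same face, so they are both in $S'$ or both outside. This gives $(S_1)$. A wall end of $W'$ is an edge where an extension stopped on $S'$ without meeting $W$. This gives $(S_2)$ and the bound on the number of wall ends. The only new pairs counted in the perimeter are at the edges where extensions stop, with at most two pairs for each, which gives the inequality.

For $(S_3)$, take a slab and a vertical segment through it that joins two consecutive floors of $S'$. Let $x_0,\dots,x_r$ be the floors of $S$ on this segment, including its ends, and let $f_0,\dots,f_r$ be their faces in $X$. By construction, a side of the slab is outside $W'$ if and only if none of the corresponding edges of $x_0,\dots,x_r$ lies on $W$. So the base of the new layer is a component of the set of points of $f_0$ from which the vertical line goes on through $f_1,\dots,f_r$. To obtain it, we transport $f_0$ to the far end of the next prism of $X$, take a component of the intersection with $f_1$, and repeat. Each intersection is taken inside an end of a prism, so by $(*)$ we always have an open disc. The ends of the new prism lie in $f_0$ and $f_r$.
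\end{proof}

We want to erase a fixed proportion of the perimeter. Let $X$ be a state with at most $N_0$ wall ends. A \emph{self-face} of $X$ is a face having the same prism on both sides. It lies in both ends of this prism. We choose an upward direction in each prism and use it to co-orient its self-faces, and we co-orient the other inner faces arbitrarily. For a point $q$ of an inner face, we let $\sigma q$ be the next point of a floor on the vertical line leaving $q$ in the direction of the co-orientation.

Set $X^+=X\setminus\emptyset$. By lemma \ref{erase}, for each inner face $a$ of $X^+$, the set $\sigma a$ lies in a single face of $X$. We say that $a$ is \emph{spiralling} if this is the face containing $a$, and we denote by $A$ the set of spiralling faces. Many of them may follow each other on a vertical line, so lemma \ref{step} does not allow us to erase them. In section \ref{sec_spiral} we will prove that we can do so nevertheless.

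\begin{lemma}\label{spiral}
We have $X^+\sim_{O(p(X)+n)}X^+\setminus A$.
\end{lemma}

\begin{proof}[Proof of lemma \ref{key}]
Suppose that $X$ has an inner face, and let $\ell>0$ be the total perimeter of the inner faces of $X^+$, so that $\ell\geq p(X^+)-O(n)$. We choose a set $\mathcal F$ of inner faces of $X^+$ with $p(\mathcal F)\geq\ell/8$.

If $p(A)\geq\ell/2$, we take $\mathcal F=A$. Otherwise, we colour the faces of $X$ red or blue, independently and uniformly. We let $\mathcal F$ consist of the inner faces $a$ of $X^+$ such that $a$ is red and $\sigma a$ is blue. An inner face that is not spiralling is chosen with probability $1/4$, so some colouring gives $p(\mathcal F)\geq\ell/8$. On a vertical line, every erased floor is then next to a blue floor, which is kept. Hence at most two consecutive floors are erased, and lemma \ref{step} applies.

In both cases, lemmas \ref{step}, \ref{erase} and \ref{spiral} show that $X'=X^+\setminus\mathcal F$ satisfies
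\[
X\sim_{O(p(X)+n)}X'\qquad\text{and}\qquad p(X')\leq\tfrac78\,p(X)+O(n).
\]
Moreover, $X'$ has at most $N_0$ wall ends and fewer floors than $X$. We iterate this from $X_0$. The perimeter remains $O(n)$, and after finitely many rounds we reach a state with no inner floor.

Finally, we turn all the panels into walls. This gives a state of perimeter $O(n)$, to which lemma \ref{step} applies. It is obtained from $H(T)$ by cutting the handles along disjoint discs, so lemma \ref{tools}(ii) finishes the proof.
\end{proof}

\section{The spiralling case}\label{sec_spiral}

It remains to prove lemma \ref{spiral}. We write
\[
X=(S,W),\qquad X^+=(S,W^+),\qquad X^{++}=X^+\setminus\emptyset=(S,W^{++}),\qquad X'=X^+\setminus A=(S',W').
\]
Then $W\subset W^+\subset W^{++}\subset W'$, and these states have perimeter $O(p(X)+n)$. We identify $A$ with the union of its faces, which is an open subset of $\Sigma$. In this section, \emph{cell} means open tile, open edge or vertex. On $A$, the map $\sigma$ is continuous, sends cells to cells, and keeps each point in its face of $X$.

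If two points of $A$ are consecutive points of $S$ on a vertical line, they lie in self-faces of the prism of $X$ between them, so their co-orientations agree. We call the components of $A\setminus W'$ \emph{bricks}. They are cross-sections of the prisms of $X'$. The bricks in a given prism can thus be numbered $b_1,\dots,b_k$ so that $\sigma b_j=b_{j+1}$ for $j<k$, while $\sigma b_k$ is an end of the prism and misses $A$.

The idea is to erase $A$ from the top downwards, in such a way that the erased part only touches the highest remaining brick of each prism. The boundary of the erased part is then short. The set $R$ below is the part not yet erased.

\begin{definition}
An open union of cells $R\subset A$ is \emph{admissible} if:
\begin{itemize}
\item[$(R_1)$] Each brick is contained in $R$ or disjoint from it.
\item[$(R_2)$] If $q\in A$ and $\sigma q\in R$, then $q\in R$.
\item[$(R_3)$] Every component of $R$ is an open disc.
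\item[$(R_4)$] If a tile $x\subset R$ has an edge in $A\setminus R$, then $\sigma x\not\subset R$.
\end{itemize}
We set $E(R)=\{q\in R \,|\, \sigma q\notin R\}$. It is a union of cells, closed in $R$.
\end{definition}

The set $A$ is admissible. For an admissible $R$, we define $X_R$ by modifying $X^{++}$ as follows. We remove the floors in $A\setminus R$. For each edge of $A\setminus R$ lying on $W'$, we add as walls the two vertical strips that lead from it to the next floors of $S$. These strips are in $W'$, by $(S_2)$ for $X'$. We have $X_A=X^{++}$. We also have $X_\emptyset=X'$, because an extension defining $W'$ can only pass a floor of $S$ at an edge of $A$.

\begin{lemma}\label{small}
If $R$ is admissible, $X_R$ is a state and $p(X_R)\leq p(X^{++})+3p(X')$.
\end{lemma}

\begin{lemma}\label{progress}
If $R$ is admissible and nonempty, $E(R)$ has a component $Z$ such that $R\setminus Z$ is admissible.
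\end{lemma}

These two lemmas imply lemma \ref{spiral}. Indeed, lemma \ref{progress} leads from $A$ to $\emptyset$ in finitely many steps. At each step the floors decrease and the walls increase, and by $(R_1)$ and $(R_2)$ the set $Z$ meets at most one brick of each prism of $X'$. So lemma \ref{step} relates $X_R$ to $X_{R\setminus Z}$ with height $O(p(X)+n)$. It also relates $X^+$ to $X^{++}$.

\begin{proof}[Proof of lemma \ref{small}]
Let $e$ be an edge of a tile of $A\setminus R$. If $e$ is not in $A$, it lies on $W^+$, so both its panels are in $W^{++}$. If it is in $A$, it is outside $R$, as $R$ is open. Then either $e$ lies on $W'$ and both its panels are walls of $X_R$, or $e$ is inside a brick and lies on no floor and no wall. So $(S_1)$ and $(S_2)$ hold at $e$. At the other edges the floors are those of $S$. There $(S_1)$ is inherited from $X^{++}$, and so is $(S_2)$, since the new strips end at edges with both tiles in $S$.

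For $(S_3)$, take a prism of $X^{++}$ with base $\beta$. Let $\beta_R$ be the set of points of $\beta$ whose vertical segment has neither endpoint in $A\setminus R$. By lemma \ref{erase}, each end of the prism lies in one face of $X^+$, hence inside $A$ or outside it. So by $(R_3)$ and $(*)$, the components of $\beta_R$ are open discs. No new wall lies over $\beta_R$. Over $\beta\setminus\beta_R$, the new walls are exactly those of $W'$. By $(R_1)$, the new walls therefore cut $\beta$ into the components of $\beta_R$ and copies of erased bricks, all of which are open discs.

Now let $(x,e)$ be a pair counted in $p(X_R)$. If $e$ lies on $W^{++}$, the pair is counted in $p(X^{++})$, and if $x\not\subset A$, it is counted in $p(X')$. Otherwise $x\subset R$, $e\subset A$, and $e$ is an end of a new strip. Then $e$ or $\sigma e$ is in $A\setminus R$, or $e=\sigma e'$ with $e'\subset A\setminus R$. In the last case $e\subset A\setminus R$ too, by $(R_2)$. Applying $(R_4)$ to $x$ or to $\sigma x$, we see that $x$ is in one of the two highest bricks of $R$ in its prism of $X'$. As $e$ is on the boundary of this brick, there are at most $2p(X')$ such pairs.
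\end{proof}

\begin{proof}[Proof of lemma \ref{progress}]
The set $E=E(R)$ is nonempty, since vertical lines meet finitely many floors. Each component of $R$ lies in a self-face $g$ of $X$. We denote by $U$ and $V$ the lower and upper ends of the corresponding prism. They are open discs of $\Sigma$ containing $g$, and $\sigma$ extends from $g$ to the vertical translation $U\to V$. This homeomorphism has no fixed point, because a vertical segment joins disjoint tiles of a handle. It preserves the orientation of $\Sigma$, because the upward direction gives $U$ and $V$ co-orientations that agree on $g$.

\emph{The first three properties.} Let $Z$ be any component of $E$. Then $R\setminus Z$ is open and satisfies $(R_2)$. It satisfies $(R_1)$, since each brick is connected and is contained in $E$ or disjoint from it. For $(R_3)$, let $Q$ be the component of $R$ containing $Z$. By $(*)$ applied in $U$, the components of $Q\setminus E=Q\cap\sigma^{-1}(R\cap g)$ are open discs. Hence $Z$ is not compact, as otherwise a simple closed curve of $Q\setminus E$ would enclose it. Since $Z$ is connected and closed in $Q$, no simple closed curve of $Q\setminus Z$ encloses a point of $Z$. This proves $(R_3)$.

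\emph{The last property.} If $R\setminus Z$ violates $(R_4)$, there is a tile $x\subset R$ with an edge in $Z$ and with $\sigma x\subset R\setminus Z$. Suppose that this happens for every $Z$, and choose such a tile for each. Let $\sigma^jx$, with $j\geq1$, be its last iterate in $R$. This iterate lies in a component of $E$, which we call the successor of $Z$.

Following successors, we find a cycle of distinct components $Z_i$, $i\in\mathbb Z/k\mathbb Z$, with tiles $x_i$ and integers $j_i\geq1$ such that $\sigma^{j_i}x_i\subset Z_{i+1}$. They all lie in the same self-face $g$. The tiles $x_i$ are outside $E$, and they are distinct because $x_i$ determines $Z_{i+1}$. Choose $q_i\in x_i$, and an arc $\gamma_i\subset Z_i\cup x_i$ from $\sigma^{j_{i-1}}q_{i-1}$ to $q_i$. These arcs are pairwise disjoint. Moreover $\sigma\gamma_i\cap\gamma_i=\emptyset$, since $\sigma Z_i$ misses $R$ and $\sigma x_i$ misses $Z_i\cup x_i$.

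To apply (F) we need a map of the whole plane, which we get by a standard covering argument. Take a compact connected polyhedron $K\subset g$ containing the arcs $\gamma_i$ and $\sigma\gamma_i$ and the points $\sigma^jq_i$, $0\leq j\leq j_i$. Take a closed disc $D\subset U$ containing $K\cup\sigma^{-1}K$. The restriction of $\sigma$ to $D$ extends to an orientation-preserving homeomorphism $\psi$ of $\Sigma$. It has no fixed point in $D$, and so, being injective, none in $\sigma D$. The set $D\cup\sigma D$ is connected, as both discs contain $K$. Let $\Omega$ be the component of the complement of the fixed points of $\psi$ that contains it. Then $\psi(\Omega)=\Omega$, and $\Omega\neq\Sigma$ by the Lefschetz theorem, so the universal cover of $\Omega$ is a plane.

Since $K\subset D$, we can choose a lift $\tilde K$ of $K$. Let $\varphi$ be the lift of $\psi$ that sends the lift of $D$ containing $\tilde K$ to the lift of $\sigma D$ containing $\tilde K$. Whenever $q$ and $\sigma q$ are in $K$, the map $\varphi$ sends the lift of $q$ in $\tilde K$ to that of $\sigma q$. Hence thin neighbourhoods of the lifted arcs satisfy the hypotheses of (F), and $\varphi$ has a fixed point. Its projection is a fixed point of $\psi$ in $\Omega$, a contradiction.
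\end{proof}

\section*{Appendix: proof of lemma \ref{tools}}

We call a triangulated ball a \emph{cone} if it is the cone on its boundary. We begin with three constructions in a simplicial triangulation.

\emph{(a) Coning a shellable ball} (see \cite{Lickorish}). We perform a 1--4 move in the first tetrahedron of the shelling. Each later tetrahedron meets the current cone in one, two or three triangles, and is absorbed into it by a 2--3, 3--2 or 4--1 move. This takes one move per tetrahedron, and every intermediate triangulation is simplicial, since it is obtained by replacing a ball with a cone.

\emph{(b) Coning a simple union of cones.} Two cones that meet in a disc form a shellable ball. Indeed, we shell the first cone, and then the second along a shelling of its boundary that begins with the disc. By (a), we can therefore cone any number of simple unions of cones with disjoint interiors. After each merger, all the cones are over triangles of the initial triangulation, each used at most twice. So the height is linear in the initial size.

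\emph{(c) Forgetting the triangulation of the 2-skeleton.} A triangulation is \emph{adapted} to a regular cellulation $Y$ if the cells of $Y$ are subcomplexes and the 3-cells are cones. Each 2-cell then spans a suspension with the apexes of the two adjacent cones. We replace it with the suspension of the cone on the boundary of the 2-cell. After that, the tetrahedra along each 1-cell form the join of a path with a cycle, and we replace the path with a path of two edges. All these balls are shellable, so each replacement is done by applying (a) forwards and then backwards. The balls of each stage have disjoint interiors. Hence an adapted triangulation is joined to the barycentric subdivision of $Y$, with height linear in its size.

\emph{Proof of (i).} A 1--4 move in each tetrahedron makes $T$ adapted to itself, and (c) leads to its barycentric subdivision. If $T$ is not simplicial, the balls may have identifications on their boundaries, but the same moves apply. We do this twice. The second statement follows, as $\tau(H(X))$ is the barycentric subdivision of $\tau(X)$.

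\emph{Proof of (ii).} For an open cell $c$ of $X$, let $H_c$ be the union of the handles of the cells of $Y$ in $c$. It is simple: by assumption if $c$ has dimension 3, and otherwise because the dual complex in $c$ is planar and contractible. The balls $H_c$ are obtained by thickening the skeleta of $X$ one after another. By the uniqueness of regular neighbourhoods \cite{RS}, they form a copy of $H(X)$. We cone them by (b), and (c) then leads to $\tau(X)$.

\emph{Proof of (iii).} By (i) we may start from the first barycentric subdivision of $X$, in which the 3-cells are cones. By (b) we obtain two cones with a common boundary. This is adapted to the regular cellulation with two cells in each dimension. So (c) leads to a fixed triangulation, and we conclude by Pachner's theorem.

\emph{Proof of (v).} A move on $A_1$ that does not involve the removed tetrahedron can be done in $A_1\#A_2$. Suppose instead that it replaces a ball $\beta$ containing this tetrahedron with a ball $\beta'$. Consider $\beta$ with the neck in place of this tetrahedron, and $\beta'$ with the neck in place of any tetrahedron. These are two triangulations of $S^2\times I$ that agree on the boundary. There are finitely many cases, so by (C) they are related by $O(1)$ moves. The whole complex stays simplicial. Indeed, no simplex outside this region joins its two boundary spheres, and every simplex spanned by vertices of one of these spheres and present outside the region already lies in that sphere. In the same way, (C) replaces the union of the neck and the rest of $\partial\Delta^4$ with one tetrahedron.

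\emph{Proof of (iv).} The handles of the cells of the sphere form a collar $N$ of it in $\tau(X)$, which lies between two balls $B_1$ and $B_2$. Let $N_1$ be the handle of one 2-cell of the sphere, and $N_2$ the union of the other handles of $N$. The union $N_2$ is simple, because a sphere minus an open 2-cell is collapsible. We cut the annulus $N_1\cap N_2$ into rectangles by three disjoint edge paths. Together with $N_1$, $N_2$ and the simplices of $B_1$ and $B_2$, this defines a regular cellulation $Y$. By (b), $\tau(X)$ is joined to a triangulation adapted to $Y$.

Now identify $N$ with $\partial\Delta^3\times[0,3]$, so that $N_1$ lies over a triangle and the three paths lie over its vertices. We retriangulate $N$ without changing its boundary: we put a neck in $\partial\Delta^3\times[1,2]$, and cone the six remaining rectangles and the four remaining balls. By (b), this triangulation of $S^3$ is also joined to one adapted to $Y$, hence by (c) to $\tau(X)$. It is a sum $A_1\#A_2$, where $A_i$ consists of $B_i$, two cones and a tetrahedron. By (a) and (b), both $A_i$ and $\tau(X_i)$ are joined to the union of $B_i$ and a cone. We conclude by (v). All these paths have height $O(\|X\|)$. \qed

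\end{document}
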